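\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{recol}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\pc}{^{\wedge}_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\holim}{holim}
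\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[The failure of functoriality]{The failure of functoriality for classifying spaces of fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a morphism of saturated fusion systems need not be induced by a map of classifying spaces. This answers the functoriality problem for $p$-local finite groups in the negative. There are counterexamples at every prime, given by injective morphisms between the fusion systems of finite simple groups. We also settle the corresponding existence problem for compact connected Lie groups: a fusion-stable unitary representation of a maximal $p$-toral subgroup of $G$ need not extend to a map $BG\to B\U(N)\pc$. The proof encodes an arbitrary homology class of a finite complex as a fusion-stable representation, and shows that a map realizing the representation lifts the class to connective $K$-homology.
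\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the classifying space of a saturated fusion system is not a functor of the fusion system, even up to homotopy. Classifying spaces of fusion systems were introduced by Broto--Levi--Oliver \cite{BLO}. By Chermak's theorem \cite{Ch} they exist and are unique, so isomorphisms of fusion systems are induced by homotopy equivalences. The \emph{functoriality problem} asks whether arbitrary morphisms are induced by maps; see the lists of open problems in \cite[\S III.7]{AKO} and \cite{AO}. Our answer is the following.

\begin{thm}[Failure of functoriality]\label{finite}
For every prime $p$ there exist finite simple groups $G$ and $H$, with Sylow $p$-subgroups $S$ and $S'$, and an injective fusion-preserving homomorphism $\rho\colon S\to S'$, such that the composite $BS\to BS'\to BH\pc$ does not extend, up to homotopy, over $BG\pc$.
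\end{thm}

Here $\rho$ is \emph{fusion-preserving} if, whenever $P\le S$ and $g\in G$ satisfy $gPg^{-1}\le S$, there is an $h\in H$ with $\rho(gxg^{-1})=h\rho(x)h^{-1}$ for all $x\in P$. These are exactly the morphisms of fusion systems $\mathcal F_S(G)\to\mathcal F_{S'}(H)$.

Theorem~\ref{finite} is deduced from a theorem on compact Lie groups, for which we need some terminology. A \emph{$p$-toral group} is a compact Lie group whose identity component is a torus of $p$-power index. A compact Lie group $G$ has a maximal $p$-toral subgroup $S$, which contains a conjugate of every $p$-toral subgroup. A representation $\rho\colon S\to\U(N)$ is called \emph{stable} if its character takes the same value on $G$-conjugate elements, or equivalently if it is fusion-preserving. A \emph{realization} of $\rho$ is a map $BG\to B\U(N)\pc$ whose restriction to $BS$ is homotopic to $B\rho$. Only stable representations can be realized. Jackowski--McClure--Oliver set up an obstruction theory for the converse \cite{JMO1,JMO2}, and to our knowledge no stable representation has been shown to have a non-zero obstruction.

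By a \emph{Levi subgroup} of a compact connected Lie group we mean the centralizer of a torus. We can now state our main theorem.

\begin{thm}[Stable representations without realization]\label{main}
Let $p$ be a prime and let $G$ be a compact connected Lie group with a Levi subgroup of type $(A_{p-1})^{2p+2}$, for instance $\PU(p)^{2p+2}$, or $\SU(m)$ with $m\ge p(2p+2)$. Then a maximal $p$-toral subgroup of $G$ has a stable unitary representation $\rho$ which has no realization.

Furthermore, for every $d\ge1$ there is an $n$ such that, if $G$ has a Levi subgroup of type $(A_{p-1})^n$, then $\rho$ can be chosen so that $\rho^{\oplus d}$ has no realization.
\end{thm}

This has a consequence for vector bundles. Let $G$ be connected, with maximal torus $T$ and Weyl group $W$. Call a virtual character $\chi\in R(G)=R(T)^W$ \emph{$p$-genuine} if $\chi|_S$ is the character of a representation. Since every element of $G$ is conjugate into $T$, restriction to $S$ identifies $p$-genuine virtual characters with isomorphism classes of stable representations. A complex vector bundle over $BG$ has a \emph{character} in $R(G)$, read off from its restriction to $BT$, and this character is $p$-genuine for all $p$ by \cite{DZ,No}. Jackowski--Oliver \cite{JO} proved that the character identifies the Grothendieck group of vector bundles over $BG$ with $R(G)$. Before group completion, both surjectivity and injectivity fail.

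\begin{thm}[Vector bundles over classifying spaces]\label{bundles}
\mbox{}
\begin{enumerate}
\item If $G$ is $\SO(3)^6$, or $\SU(m)$ with $m\ge12$, then some virtual character of $G$ is $p$-genuine for every prime $p$, but is not the character of a vector bundle over $BG$.
\item There are infinitely many pairwise non-isomorphic complex vector bundles of rank $128$ over $B\SO(3)^3$ with the same character.
\end{enumerate}
\end{thm}

All three theorems come from one construction. An \emph{$n$-coloured complex} is a finite simplicial complex $X$ of dimension $n-1$ whose vertices are coloured by $1,\dots,n$, in such a way that the vertices of each simplex have distinct colours. The barycentric subdivision of any finite simplicial complex of dimension $n-1$ is an example. To a class $z\in\widetilde H_{n-1}(X;\Z)$ and a large integer $M$, Construction~\ref{rep} attaches a stable representation $\rho_z$ for the group $\PU(p)^n$. Write $ku$ for connective complex $K$-theory.

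\begin{thm}[Realizations and $K$-homology]\label{khom}
\mbox{}
\begin{enumerate}
\item Every realization $f$ of $\rho_z$ determines a class $\kappa(f)\in\widetilde{ku}_{n-1}(X)\otimes\Z_p$. It depends only on the homotopy class of $f$, and its image in $\widetilde H_{n-1}(X;\Z_p)$ is $z$.
\item Suppose that $p=2$, that all maximal simplices of $X$ have dimension $n-1$, and that $M\ge |z_\sigma|+(n-1)/2$ for each coefficient $z_\sigma$ of the cycle $z$. Then for every lift $\tilde z\in\widetilde{ku}_{n-1}(X)$ of $z$, there is a vector bundle over $B\SO(3)^n$ which realizes $\rho_z$ and has invariant $\tilde z\otimes1$.
\end{enumerate}
\end{thm}

\subsubsection*{Structure of the paper and outline of the proof}
The proof has features in common with the classification of $2$-compact groups by Andersen--Grodal \cite{AG}. They build a map between classifying spaces from a homotopy-compatible family of maps on centralizers, that is, from an element of a $\lim^0$. To decide whether the family can be made rigid, they pass to covers and change to a second diagram of subgroups, over which the obstruction groups were already known to vanish. We follow them in using centralizers (in the Prestep) and covers (in the appendix), but work with a diagram over which the obstruction is a known \emph{non-zero} class. The classification theorem itself is not used.

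\smallskip\noindent\emph{Prestep (Section~\ref{reduction}):}
We show that a stable representation for the centralizer of a torus in $G$ occurs, after a twist, as a weight space of a stable representation for $G$. This reduces the construction to the group $\PU(p)^n$.

\smallskip\noindent\emph{Step 1 (Section~\ref{step1}):}
We construct $\rho_z$. Stability amounts to one linear condition for each factor $\PU(p)$, and together these conditions say that $z$ is a cycle.

\smallskip\noindent\emph{Step 2 (Section~\ref{step2}):}
We restrict a realization to a diagram of finite $p$-groups indexed by the faces of an $n$-cube. This gives a $p$-completed family of configurations of points of $X$ labelled by vector spaces, and hence a class in $K$-homology.

\smallskip\noindent\emph{Step 3 (Section~\ref{step3}):}
We choose a class $z$ which does not lift to $K$-homology.

\smallskip\noindent
Section~\ref{consequences} proves the remaining statements above. The appendix uses the passage to covers alone to give a second counterexample to functoriality, with a small solvable source and a projective linear target.

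\subsubsection*{Related work}
We refer to \cite{Gr} for background on maps between classifying spaces. The general positive results on our problem all involve some stabilization. Ragnarsson \cite{Ra} proved functoriality for classifying spectra. Castellana--Libman \cite{CL} realized morphisms after enlarging the target to a wreath product. Unitary representations can be realized after adding further summands, by Jackowski--Oliver \cite{JO} and Cantarero--Castellana--Morales \cite{CCM}. Without stabilization, Ziemia\'nski \cite{Zi} and Lubawski--Ziemia\'nski \cite{LZ} showed that the obstructions vanish in important cases.

In the negative direction, Jackowski--McClure--Oliver \cite{JMO2} showed that realizations need not be unique, using the source $\SO(3)\times\SO(3)$ and an orthogonal target. Theorem~\ref{bundles}(2) is a unitary relative of their example. For infinite discrete groups, Degrijse--Leary \cite{DL} found compatible families of representations of the finite subgroups which do not come from equivariant vector bundles. The configuration model for $K$-homology is due to Segal \cite{Se}. The homology class in Step 3 is modelled on Thom's example \cite{Th} of a class not represented by a manifold.

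\section{Reduction to products of projective unitary groups}\label{reduction}

In this section we extend stable representations from a Levi subgroup to the ambient group.

\begin{prop}[Extension from a centralizer]\label{extension}
Let $L$ be a Levi subgroup of a compact connected Lie group $G$, let $Z$ be the identity component of the center of $L$, and let $\eta\in R(L/Z)\subseteq R(L)$. There exist a linear character $\lambda$ of $L$ and an element $\chi\in R(G)$ with the following properties.
\begin{enumerate}
\item The part of $\chi|_L$ on which $Z$ acts by $\lambda$ is $\lambda\eta$.
\item For each prime $r$, if $\eta$ is $r$-genuine for $L$, then $\chi$ is $r$-genuine for $G$.
\end{enumerate}
If $L\ne G$, then $\lambda|_Z$ can be chosen outside any given finite set.
\end{prop}

\begin{proof}
For $L=G$ take $\lambda=1$ and $\chi=\eta$, so assume $L\neq G$. Let $T\le L$ be a maximal torus, with normalizers $\cN_L\le\cN$ and Weyl groups $W_L\le W$ in $L$ and $G$. Fix a $W$-invariant inner product on the space of weights, and for $w\in W$ let $\pi_w$ be the orthogonal projection onto the fixed space of $w$. By the Peter--Weyl theorem there is a representation $Y$ of $G$ such that $Y^T$ contains the regular representation of $W$. Let $C$ bound the norms of the weights of $\eta$ and of $Y$.

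Choose a weight $\lambda$ with stabilizer $W_L$; it extends to a linear character of $L$. There is a constant $0\le c<1$ such that, for all $\lambda'\in W\lambda$ and $w\in W$,
\[
|\pi_w\lambda'|\le c|\lambda|\ \text{ if }w\lambda'\ne\lambda',\qquad
(\lambda',\lambda)\le c|\lambda|^2\ \text{ if }\lambda'\ne\lambda .
\]
The same $c$ works for all positive multiples of $\lambda$. After replacing $\lambda$ by any sufficiently large multiple, we have $c|\lambda|+2C<|\lambda|$, and distinct points of $W\lambda$ are more than $2C$ apart. Call a weight $\mu$ \emph{small} if $|\mu|\le c|\lambda|+C$. Put
\[
\chi_0=\sum_{w\in W/W_L}w(\lambda\eta)\in R(T)^W=R(G),\qquad
\xi=\Ind_{\cN_L}^{\cN}(\lambda\eta)\in R(\cN).
\]

We claim that if $\mu$ is not small, then the $\mu$-weight spaces of $\chi_0$ and $\xi$ agree as virtual representations of the stabilizer $\cN_\mu$. Let $g\in\cN_\mu$ have image $w\in W$, and let $T_w$ be the identity component of $T^w$. The trace of $g$ on the $\mu$-weight space of $\chi_0$ is the Fourier coefficient at $\mu|_{T_w}$ of the function $t\mapsto\chi_0(tg)$ on $T_w$. The group $C_G(T_w)$ is connected and contains $g$ and $T$, so $g$ is conjugate in this group to some $t_0\in T$. Hence the trace equals
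\begin{equation}\label{trace}
\sum_{\pi_w\nu=\mu}m_\nu\,\nu(t_0),
\end{equation}
where $m_\nu$ is the multiplicity of the weight $\nu$ in $\chi_0$.

A weight $\nu$ contributing to \eqref{trace} is within distance $C$ of some $\lambda'\in W\lambda$. Since $\mu$ is not small, $w$ fixes $\lambda'$, and so $|\mu-\lambda'|\le C$. Thus if $\mu$ has distance more than $C$ from $W\lambda$, both weight spaces in the claim are zero. Otherwise we may conjugate and assume $|\mu-\lambda|\le C$. Then $\cN_\mu\le\cN_L$, and only weights of $\lambda\eta$ contribute to \eqref{trace}. We may now choose $t_0$ conjugate to $g$ in $C_L(T_w)$. The same computation in $L$ then identifies \eqref{trace} with the trace of $g$ on the $\mu$-weight space of $\lambda\eta$, which is also that of $\xi$. This proves the claim.

By Clifford theory, $\chi_0|_{\cN}-\xi$ is therefore an integral combination of irreducible representations of $\cN$ with small weights. Let $V_\mu$ be the irreducible representation of $G$ with extreme weight $\mu$. The $\mu$-weight space of $V_\mu\otimes Y$ contains $\Ind_T^{\cN_\mu}\mu$, so $V_\mu\otimes Y$ contains every irreducible representation of $\cN$ having $\mu$ as a weight. By adding to $\chi_0$ enough representations $V_\mu\otimes Y$ with $\mu$ small, we obtain $\chi\in R(G)$ such that $\chi|_{\cN}-\xi$ is a genuine character.

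The preimage in $\cN$ of a Sylow $r$-subgroup of $W$ is a maximal $r$-toral subgroup of $G$. If $\eta$ is $r$-genuine, the Mackey formula shows that $\xi$ is genuine on this subgroup, which gives (2). For (1), note that a weight $\nu$ with $\nu|_Z=\lambda|_Z$ satisfies $(\nu,\lambda)=|\lambda|^2$. This is impossible for the weights of the added representations, whose norms are at most $c|\lambda|+2C$. It is also impossible for the weights of $w(\lambda\eta)$ with $w\notin W_L$, which satisfy $(\nu,\lambda)\le(c|\lambda|+C)|\lambda|$.
\end{proof}

\section{Preliminaries on cubical diagrams}

Let $J$ be the poset $+\to0\leftarrow-$. An element $\eps\in J^n$ determines a face $F_\eps$ of the cube $[-1,1]^n$, on which $x_j=\pm1$ if $\eps_j=\pm$, and $x_j$ is free if $\eps_j=0$. Arrows of $J^n$ correspond to inclusions of faces. The homotopy limit of a diagram of spaces $\mathcal Y$ over $J^n$ is the space of compatible families of maps $F_\eps\to\mathcal Y(\eps)$.

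Let $X$ be an $n$-coloured complex. For $K\subseteq[n]=\{1,\dots,n\}$, let $X_K$ be the set of simplices whose set of colours is $K$, with $X_\emptyset$ a point. Passing to faces gives maps $X_K\to X_{K'}$ for $K'\subseteq K$. We order the vertices of a simplex by colour. Then $\widetilde H_{n-1}(X;\Z)$ is the group of elements of $\Z[X_{[n]}]$ which map to zero in $\Z[X_{[n]\setminus\{j\}}]$ for every $j$.

For $\eps\in J^n$ write $X_\eps=X_{\{j\,:\,\eps_j\ne0\}}$. For a spectrum $E$, let $\cD_E$ be the diagram $\eps\mapsto E\wedge(X_\eps)_+$. When $E$ is the Eilenberg--Mac\,Lane spectrum of a ring $R$, an element of $\pi_0\holim\cD_E$ is a compatible family of elements $m_\eps\in R[X_\eps]$.

\begin{lemma}\label{cube}
There are homomorphisms, natural in $E$,
\begin{gather*}
\Delta\colon\pi_0\holim\cD_E\to\widetilde E_{n-1}(X),\\
i\colon\widetilde E_{n-1}(X)\to\pi_0\holim\cD_E,\qquad
\delta\colon E_0(X_{[n]})\to\pi_0\holim\cD_E,
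\end{gather*}
with $\Delta i=1$ and $\Delta\delta=0$. In ordinary homology,
\[
\Delta(m)=\sum_{\eps\in\{\pm\}^n}\eps_1\cdots\eps_n\,m_\eps,
\]
the family $i(z)$ has value $z$ at $(+,\dots,+)$ and $0$ at the other vertices of the cube, and $\delta(y)$ has value $y$ at every vertex.
\end{lemma}

\begin{proof}
For a map $u\colon A\to C$ of spectra, or of diagrams of spectra, there is a natural splitting
\[
\holim(A\xrightarrow{u}C\xleftarrow{u}A)\simeq\fib(u)\vee A.
\]
Here $\fib(u)$ is included in the first coordinate and $A$ is included diagonally, so the projection to $\fib(u)$ covers the difference of the two coordinates. Apply this in each of the $n$ directions. Among the resulting summands of $\holim\cD_E$ are the total fiber of the cube $K\mapsto E\wedge(X_K)_+$, and the spectrum $E\wedge(X_{[n]})_+$. We let $\Delta$ be the projection to the first of these, and $i$ and $\delta$ the two inclusions.

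The total fiber is the $n$-fold desuspension of the total cofiber, and $\hocolim_{K\ne\emptyset}X_K$ is the barycentric subdivision of $X$. Hence the total fiber is $\Sigma^{1-n}\fib(E\wedge X_+\to E)$, and its $\pi_0$ is $\widetilde E_{n-1}(X)$. In ordinary homology the total complex of the cube is the augmented simplicial chain complex of $X$. So the identification agrees with the one above up to a global sign, which we absorb.
\end{proof}

\begin{recol}[Segal's model for $ku$]\label{segal}
For a finite set $I$, let $\cA(I)$ be the space of families $(E_i)_{i\in I}$ of pairwise orthogonal finite-dimensional subspaces of $\C^\infty$. It is a functor of $I$, by summing over fibers. These spaces form a $\Gamma$-space whose spectrum is $ku$ \cite{Se}. Group completion thus gives maps $\cA(I)\to\Omega^\infty(ku\wedge I_+)$, natural in $I$ for a suitable model of the target. On components they record the dimension vector $(m_i)\in\Z[I]$. On a given component they are the stabilization map $\prod_iB\U(m_i)\to\prod_iB\U$.
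\end{recol}

\begin{recol}[The Dwyer--Zabrodsky theorem]\label{dz}
For a finite $p$-group $Q$, let $\cR(Q)$ be the space of $N$-dimensional subspaces of $\C^\infty$ equipped with a unitary action of $Q$. It has one component $\cR(Q)_\rho\simeq BC_{\U(N)}(\rho)$ for each isomorphism class $\rho$ of representations. The Borel construction on the tautological bundle gives a map
\[
\cR(Q)\to\map(BQ,B\U(N)\pc),
\]
natural in $Q$. It is a bijection on components, and a $p$-completion on each component; see \cite{DZ} and \cite[\S3]{JMO1}. Likewise, for a finite group $H$, the set $[BQ,BH\pc]$ is the set of conjugacy classes of homomorphisms $Q\to H$.
\end{recol}

\section{First part of the proof of Theorem~\ref{main}: Representations from cycles}\label{step1}

Let $\zeta=e^{2\pi i/p}$, and let $T\le\PU(p)$ be the torus of classes of matrices $\operatorname{diag}(t_0,\dots,t_{p-1})$. Let $a$ be the class of $\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$ and $b$ the class of the cyclic permutation matrix. Then $S_1=T\rtimes\langle b\rangle$ is a maximal $p$-toral subgroup, and $V=\langle a,b\rangle\cong(\Z/p)^2$. The class $\omega$ of the Fourier matrix $(\zeta^{ij})$ normalizes $V$ and interchanges $\langle a\rangle$ and $\langle b\rangle$. An element of $S_1\setminus T$ is represented by a matrix with characteristic polynomial of the form $x^p-u$, and so it is conjugate to $a$.

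For an integer $v\ge1$, define representations of $S_1$ by
\[
\theta_v=\bigoplus_{i=1}^{p-1}\Ind_T^{S_1}(t_i/t_0)^v,\qquad
\gamma_v=\theta_v^{\oplus(p-1)}\oplus\theta_{pv}.
\]
The character of $\theta_v$ is $\sum_{i\ne j}(t_i/t_j)^v$ on $T$ and is zero outside $T$. Suppose that $p\nmid v$. Then
\begin{equation}\label{values}
\theta_v(a)=-p,\qquad\theta_{pv}(a)=p(p-1),\qquad\gamma_v(a)=0.
\end{equation}
Since $\Ind_T^{S_1}\mu$ restricts to $\Ind_{\langle a\rangle}^V\mu$ on $V$, we also have
\begin{equation}\label{onV}
\theta_v|_V=\sum_{\phi(a)\ne1}\phi,\qquad
\theta_{pv}|_V=(p-1)\sum_{\phi(a)=1}\phi,
\end{equation}
where $\phi$ runs over the linear characters of $V$.

\begin{construction}[The representation of a cycle]\label{rep}
Let $X$ be an $n$-coloured complex, and identify its vertices with distinct positive integers prime to $p$. Let $z=\sum z_\sigma\sigma\in\widetilde H_{n-1}(X;\Z)$, and let $M\ge\max|z_\sigma|$ be a positive integer. Put
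\[
\rho_z=\sum_{\sigma=(v_1,\dots,v_n)\in X_{[n]}}
\bigl(M\,\gamma_{v_1}\boxtimes\cdots\boxtimes\gamma_{v_n}
+z_\sigma\,\theta_{v_1}\boxtimes\cdots\boxtimes\theta_{v_n}\bigr).
\]
As $\theta_v$ is a summand of $\gamma_v$, this is a genuine representation of $S_1^n$. Its restriction to $T^n$ is invariant under the Weyl group, and so defines a virtual character $\eta_z\in R(\PU(p)^n)$.
\end{construction}

\begin{prop}\label{stable}
The restriction of $\eta_z$ to $S_1^n$ is the character of $\rho_z$. In particular $\rho_z$ is stable and $\eta_z$ is $p$-genuine.
\end{prop}

\begin{proof}
The two functions agree on $T^n$, and the character of $\rho_z$ vanishes outside $T^n$. An element of $S_1^n\setminus T^n$ is conjugate to an element of $T^n$ whose $j$th coordinate is $a$, for some $j$. We must show that $\eta_z$ vanishes at such an element. The terms with coefficient $M$ vanish by \eqref{values}. The remaining terms cancel, because $\theta_{v_j}(a)$ does not depend on $v_j$ and $z$ maps to zero in $\Z[X_{[n]\setminus\{j\}}]$.
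\end{proof}

\section{Second part of the proof of Theorem~\ref{main}: The obstruction to rigidification}\label{step2}

We keep the notation of Construction~\ref{rep}. Say that the weights $(t_i/t_j)^v$ and $(t_i/t_j)^{pv}$, for $i\ne j$, \emph{belong to} the vertex $v$. Choose $k\ge1$ so large that weights belonging to different vertices have different restrictions to $T_k=\{t\in T:t^{p^k}=1\}$. Put
\[
P_+=T_k\rtimes\langle b\rangle,\qquad P_0=V,\qquad P_-=\omega P_+\omega^{-1},
\]
so that $P_+\ge P_0\le P_-$, and let $\widetilde P_+,\widetilde P_0,\widetilde P_-$ be the preimages in $\SU(p)$. To accommodate the center of a Levi subgroup, fix also a finite abelian $p$-group $A$ and a linear character $\lambda$ of $A$. For $\eps\in J^n$ set
\[
Q_\eps=A\times\widetilde P_{\eps_1}\times\cdots\times\widetilde P_{\eps_n},\qquad
\mathcal B=\hocolim_{\eps\in(J^n)^{\mathrm{op}}}BQ_\eps .
\]

\begin{prop}\label{obstruction}
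Let $f\colon\mathcal B\to B\U(N)\pc$ be a map, and let $\rho_\eps$ be the representation of $Q_\eps$ corresponding to $f|_{BQ_\eps}$. Suppose that, for every $\eps$, the part of $\rho_\eps$ on which $A$ acts by $\lambda$ has character $\lambda\boxtimes\eta_z$. Then the homotopy class of $f$ determines a class $\kappa(f)\in\widetilde{ku}_{n-1}(X)\otimes\Z_p$ whose image in $\widetilde H_{n-1}(X;\Z_p)$ is $z$.
\end{prop}

\begin{proof}
Let $\alpha$ be the linear character of $V$ with $\alpha(a)=\zeta$ and $\alpha(b)=1$. We first construct a map of diagrams
\begin{equation}\label{label}
\cR(Q_\eps)_{\rho_\eps}\longrightarrow\cA(X_\eps).
\end{equation}
Given a point of the source, let $E'$ be the subspace on which $A$ acts by $\lambda$. It is a representation of $P_\eps=\prod_jP_{\eps_j}$ with character $\eta_z$. For each $j$ with $\eps_j\ne0$, decompose $E'$ into weight spaces for the subgroup $T_k$, respectively $\omega T_k\omega^{-1}\cong T_k$, of the $j$th factor. Then collect the weights belonging to the same vertex. This gives a $P_\eps$-invariant orthogonal decomposition of $E'$, indexed by the vertices of colour $j$.

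These decompositions have a common refinement. By the formula for $\rho_z$, a tuple of vertices indexing a non-zero piece of it spans a simplex of $X$. Thus $E'=\bigoplus_{\tau\in X_\eps}E'_\tau$. Let $E_\tau\subseteq E'_\tau$ be the subspace on which $V^n$ acts by $\alpha^{\boxtimes n}$. The family $(E_\tau)$ defines \eqref{label}. Restriction along an arrow of $J^n$ forgets some of the decompositions, so \eqref{label} is a strict map of diagrams.

We compute the dimension vector $m_\eps$ of $(E_\tau)$ at a vertex $\eps\in\{\pm\}^n$. Conjugation by $\omega$ in the coordinates with $\eps_j=-$ identifies $P_\eps$ with $P_+^n$ and preserves $\eta_z$. In those coordinates it replaces $\alpha$ by the character $\alpha'(x)=\alpha(\omega x\omega^{-1})$, which is trivial on $a$. By \eqref{onV}, both $\alpha$ and $\alpha'$ occur $p-1$ times in $\gamma_v$. In $\theta_v$, the character $\alpha$ occurs once and $\alpha'$ does not occur. Therefore
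\begin{equation}\label{dimension}
m_\eps=M(p-1)^n\sum_{\sigma\in X_{[n]}}\sigma+
\begin{cases}z&\text{if }\eps=(+,\dots,+),\\0&\text{otherwise.}\end{cases}
\end{equation}

Recollections~\ref{segal} and~\ref{dz} now give maps of diagrams
\[
\map(BQ_\eps,B\U(N)\pc)_{\rho_\eps}\longleftarrow\cR(Q_\eps)_{\rho_\eps}
\longrightarrow\Omega^\infty\bigl(ku\pc\wedge(X_\eps)_+\bigr)_{m_\eps},
\]
where subscripts denote components. The left-hand map is an objectwise $p$-completion. The spaces on the right are finite products of copies of $B\U\pc$, and so are $p$-complete. Applying $p$-completion and then homotopy limits, we get a map
\[
\pi_0\holim_\eps\map(BQ_\eps,B\U(N)\pc)_{\rho_\eps}\longrightarrow\pi_0\holim\cD_{ku\pc}.
\]
The homotopy class of $f$ is an element of the source. Define $\kappa(f)$ by applying $\Delta$ to its image. By Lemma~\ref{cube} and \eqref{dimension}, the image of $\kappa(f)$ in homology is $\sum_\eps\eps_1\cdots\eps_nm_\eps=z$.
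\end{proof}

\begin{proof}[Proof of Theorem~\ref{khom}(1)]
Take $A=1$, and pull a realization of $\rho_z$ back along the map $\mathcal B\to B\PU(p)^n$ induced by the homomorphisms $Q_\eps\to P_\eps$. Each $P_\eps$ is conjugate into $S_1^n$, so $\rho_\eps$ has character $\eta_z$ by Proposition~\ref{stable}. Now apply Proposition~\ref{obstruction}.
\end{proof}

\section{Third and final part of the proof of Theorem~\ref{main}: Cycles which do not lift}\label{step3}

Call an integral homology class \emph{liftable} if its image in $\Z_p$-homology comes from $ku\pc$-homology. Maps of spaces take liftable classes to liftable classes.

\begin{lemma}\label{cycle}
For $n=2p+2$ there are an $n$-coloured complex $X$ and a class $z\in\widetilde H_{n-1}(X;\Z)$ which is not liftable. For every $d\ge1$ there are $n$, $X$ and $z$ such that $dz$ is not liftable.
\end{lemma}

\begin{proof}
A homology class of degree $n-1$ in any space is the image of a class on a finite simplicial complex of dimension $n-1$. Its barycentric subdivision is $n$-coloured. So it suffices to find the required classes in arbitrary spaces.

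The Milnor operation $Q_1$ annihilates the generator $\iota\in H^0(ku\pc;\F_p)$ \cite[Part III, \S16]{Ad}. Let $Y$ be a pointed space, let $u\in\widetilde H^*(Y;\F_p)$, and let $h$ be the homology class given by a map from a sphere to $ku\pc\wedge Y$. Since $Q_1$ is a derivation, $\iota\otimes Q_1u=Q_1(\iota\otimes u)$, and this class pulls back to zero on the sphere. Hence $\langle Q_1u,h\rangle=0$ for every liftable class $h$.

Take $Y=B(\Z/p)^2$, with basis $x_1,x_2$ of $H^1(Y;\F_p)$ and Bocksteins $y_i=\beta x_i$. Then
\[
\beta Q_1(x_1x_2)=\pm(y_1^py_2-y_1y_2^p)\ne0 .
\]
Choose a class in $H_{2p+2}(Y;\F_p)$ on which this element is non-zero, and let $h\in H_{2p+1}(Y;\Z)$ be its integral Bockstein. Then $\langle Q_1(x_1x_2),h\rangle\ne0$, so $h$ is not liftable.

For the second statement, suppose that $dh$ is liftable for every homology class $h$ of every finite complex. The same then holds for finite spectra. By Spanier--Whitehead duality, $d$ times the inclusion of any finite skeleton of $H\Z$ lifts to $ku\pc$. The sets of homotopy classes of lifts form a tower of non-empty compact Hausdorff spaces. We thus obtain a map $H\Z\to ku\pc$ inducing multiplication by $d$ on $\pi_0$. But its composite with $ku\pc\to KU\pc$ is null, since $H\Z$ has trivial mod $p$ $K$-homology. This is a contradiction.
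\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $n$, $X$ and $z$ as in Lemma~\ref{cycle}, and let $L\le G$ be a Levi subgroup of type $(A_{p-1})^n$. The quotient of $L$ by its center is $\PU(p)^n$. The universal cover of the derived subgroup of $L$ is a homomorphism $\SU(p)^n\to L$ over $\PU(p)^n$. Apply Proposition~\ref{extension} to the inflation of $\eta_z$. By Proposition~\ref{stable}, the resulting $\chi\in R(G)$ is $p$-genuine, so it defines a stable representation $\rho$.

Let $A$ be a finite $p$-subgroup of the torus $Z$ which is large enough to distinguish $\lambda$ from the other characters of $Z$ occurring in $\chi|_L$. Multiplication in $L$ gives compatible homomorphisms
\begin{equation}\label{test}
Q_\eps\le A\times\SU(p)^n\longrightarrow G,
\end{equation}
and hence a map $\mathcal B\to BG$. Suppose that $\rho$ has a realization, and pull it back to $\mathcal B$. The image of $Q_\eps$ is conjugate into $S$, so $\rho_\eps$ has character $\chi$. By Proposition~\ref{extension}(1), the hypothesis of Proposition~\ref{obstruction} holds. Thus $z$ is liftable, a contradiction.

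Finally, $d\eta_z$ is the character which Construction~\ref{rep} attaches to $dz$ and $dM$. So the same argument shows that a realization of $\rho^{\oplus d}$ makes $dz$ liftable.
\end{proof}

\section{Proofs of the results on finite groups and vector bundles}\label{consequences}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $n=2p+2$ and $m=pn+1$, so that $m$ is prime to $2p$. Carry out the proof of Theorem~\ref{main} for $\SU(m)$ and its block diagonal subgroup $L=\mathrm S(\U(p)^n\times\U(1))$. Choose $\lambda$ so that $\lambda|_Z$ occurs neither in the trivial nor in the standard representation. Adding copies of these two representations to $\chi$ does not affect the argument. So we may assume that $\rho$ is faithful and that its dimension $N$ is prime to $2p$.

The images of the homomorphisms \eqref{test} consist of matrices over $\Z[1/p,\zeta']$, where $\zeta'$ is a primitive $p^e$th root of unity and $e$ is large. By Dirichlet's theorem there is a prime $q$ with $q\equiv1\bmod p^e$ and $q\equiv2\bmod m$. Then $m$ is prime to $q-1$, so $G=\SL_m(\F_q)$ is simple. Fix a place of $\overline{\mathbb Q}$ above $q$, and use it both to reduce matrices and to define Brauer characters. Reducing \eqref{test} gives compatible homomorphisms $Q_\eps\to G$.

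Let $S$ be a Sylow $p$-subgroup of $G$. The Brauer lift of its defining representation is an injective homomorphism $j\colon S\to\SU(m)$, which we may take to land in the given maximal $p$-toral subgroup. Elements conjugate in $G$ have the same eigenvalues, so their images under $j$ are conjugate. Hence $\rho j$ is a faithful $G$-stable representation of $S$. If we conjugate $Q_\eps\to G$ into $S$ and compose with $j$, each element acquires the same eigenvalues as under \eqref{test}. So $\chi$ pulls back to the same character of $Q_\eps$ as before. By Proposition~\ref{obstruction}, there is no map $BG\to B\U(N)\pc$ realizing $\rho j$.

Now choose a prime $r$ with $r\equiv1\bmod|S|$ and $r\equiv2\bmod N$. Then $H=\SL_N(\F_r)$ is simple and $\GL_N(\F_r)=H\times\F_r^\times$. By \cite[Thm.~1.4]{FM} there is an equivalence $B\GL_N(\overline\F_r)\pc\simeq B\U(N)\pc$. On diagonal matrices it is induced by an identification of the $p$-power roots of unity of $\overline\F_r$ and $\C$. Using this identification, let $\bar\rho\colon S\to\GL_N(\F_r)$ be the representation with Brauer lift $\rho j$.

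The homomorphism $\bar\rho$ is injective. It is fusion-preserving, since representations in coprime characteristic are determined by their Brauer characters. Its determinant is constant on $G$-conjugate elements, and so is trivial by the focal subgroup theorem. As $\GL_N(\F_r)$ is the product of $H$ and its center, $\bar\rho$ is a fusion-preserving homomorphism into a Sylow $p$-subgroup of $H$.

By Recollection~\ref{dz}, the composite $BS\to BH\pc\to B\U(N)\pc$ is induced by a representation of $S$. Restricting to cyclic subgroups, which can be diagonalized, we see that this representation is $\rho j$. An extension of $B\bar\rho$ over $BG\pc$ would therefore realize $\rho j$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{khom}(2)]
Here $\PU(2)=\SO(3)$ and $S_1=\mathrm O(2)$. We divide the proof into three steps.

\smallskip\noindent\emph{Step 1: A bundle on the cube.}
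By Lemma~\ref{cube}, the element
\[
i(\tilde z)+\delta\Bigl(M\sum_\sigma\sigma\Bigr)\in\pi_0\holim\cD_{ku}
\]
has the dimension vectors \eqref{dimension}, and $\Delta$ maps it to $\tilde z$. By the assumptions on $X$ and $M$, all coefficients of all $m_\eps$, for $\eps\in J^n$, are at least $(n-1)/2$. The fiber of $B\U(s)\to B\U$ is $2s$-connected. So, by induction over the faces of the cube, our element lifts to a point of $\holim\cA(X_\eps)$.

This point is a Hermitian vector bundle $E$ on $[-1,1]^n$, together with compatible orthogonal decompositions of the restrictions $E|_{F_\eps}$, indexed by the sets $X_\eps$.

\smallskip\noindent\emph{Step 2: A bundle on the classifying space.}
Let $\Gamma\cong\Sigma_4$ be the normalizer of $V$ in $\SO(3)$, and let $D=\Gamma\cap S_1$, a dihedral group of order $8$. Let $Y$ be the quotient of $\SO(3)/D\times[0,1]$ in which the end $0$ is collapsed to $\SO(3)/\Gamma$ and the end $1$ to $\SO(3)/S_1$. The map $Y_{h\SO(3)}\to B\SO(3)$ is a mod $2$ homology equivalence \cite{DMW}.

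Put $U_+=\theta_1|_D$ and $U_-=\theta_2|_D$. For each odd $v$ we have $\theta_v|_D\cong U_+$ and $\theta_{2v}|_D\cong U_-$, and we fix such isomorphisms. The character of $U=U_+\oplus U_-$ is $4$ at the identity, $-2$ on elements of order $4$, and $0$ on involutions. Hence the action of $D$ on $U$ extends to $\Gamma$, as the sum of the sign representation and the reduced permutation representation. Fix such an extension.

Consider the bundle on $[0,1]^n$ whose fiber at $y$ is
\[
\bigoplus_{\eps\in\{\pm\}^n}E_{(\eps_1y_1,\dots,\eps_ny_n)}\otimes U_{\eps_1}\otimes\cdots\otimes U_{\eps_n},
\]
with its action of $D^n$. Where $y_j=0$, the summands pair up so that the $j$th tensor factor becomes $U$, and the action of the $j$th copy of $D$ extends to $\Gamma$. Where $y_j=1$, the fibers of $E$ are decomposed according to the vertices $v$ of colour $j$. There the action extends to $S_1$, which acts on the piece indexed by $v$ through $\theta_v$ if $\eps_j=+$ and through $\theta_{2v}$ if $\eps_j=-$. The extensions for different $j$ commute.

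Since $[0,1]^n$ is the orbit space of $Y^n$, with exactly these isotropy groups, we obtain an $\SO(3)^n$-vector bundle on $Y^n$. By \eqref{dimension}, its fiber at $(1,\dots,1)$ is $\rho_z$. Its Borel construction therefore gives a realization $f\colon B\SO(3)^n\to B\U(N)^\wedge_2$ of $\rho_z$.

The map $BS_1^n\to B\SO(3)^n$ is a $\Z[1/2]$-homology equivalence, so $\rho_z$ also gives a map $B\SO(3)^n\to B\U(N)[1/2]$. The two maps become homotopic in the rationalization of $B\U(N)^\wedge_2$, because their rational Chern classes agree on the maximal torus. By the arithmetic square, $f$ comes from a vector bundle.

\smallskip\noindent\emph{Step 3: The invariant.}
Define a path $c\colon[-1,1]\to Y$ by $c(x)=(D,x)$ for $x\ge0$ and $c(x)=(\omega D,-x)$ for $x\le0$. It is continuous because $\omega\in\Gamma$. The path is fixed by $V$, and its endpoints are fixed by $P_+$ and $P_-$. Hence $c^n$ lifts the map $\mathcal B\to B\SO(3)^n$ to the Borel construction of $Y^n$. So $\kappa(f)$ is computed by pulling our equivariant bundle back along $c^n$ and applying \eqref{label}.

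By \eqref{onV}, the character $\alpha$ occurs once in $U_+$ and not in $U_-$, while $\alpha'$ occurs once in $U_-$ and not in $U_+$. Moreover $\omega$ carries the $\alpha'$-line of $U$ to the $\alpha$-line. It follows that the $\alpha^{\boxtimes n}$-isotypic part of the pulled back bundle is isomorphic to $E$, with its given decompositions. Thus $\kappa(f)=\tilde z\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundles}]
For (1), take $p=2$ in the proof of Theorem~\ref{main}. The Weyl group of $L$ is a $2$-group, so for odd $r$ a maximal torus of $L$ is a maximal $r$-toral subgroup. Hence $\eta_z$ is $r$-genuine for all primes $r$, and by Proposition~\ref{extension}(2) so is $\chi$. A vector bundle with character $\chi$ would give a realization of $\rho$.

For (2), let $X$ be the disjoint union of two $2$-simplices, and take $n=3$, $z=0$ and $M=1$. Then $\rho_z$ has dimension $2\cdot4^3=128$. Every element of $\widetilde{ku}_2(X)\cong\Z$ lifts $z$, so Theorem~\ref{khom} gives infinitely many bundles with character $\eta_z$ and distinct invariants.
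\end{proof}

\section{Appendix: A solvable example}

In \cite{AG}, lifting a compatible family of maps to the simply connected covers is what makes the obstructions vanish. Conversely, a fusion-preserving homomorphism can be obstructed because it has no fusion-preserving lift to a cover. This cannot be used for the targets above, but it gives a small example.

\begin{prop}
For every prime $p$ there are a finite solvable group $G$ with Sylow $p$-subgroup $S$, a group $H=\PGL_N(\F_q)$, and a fusion-preserving homomorphism $S\to H$ which is not induced by a map $BG\pc\to BH\pc$. For $p=2$ one can take $|G|=576$.
\end{prop}

\begin{proof}
Let $r\equiv1\bmod p$ be a prime, and let $K=\Z/r\rtimes C$ be the Frobenius group with complement $C$ of order $p$. Let $U$ be the module of vectors with coordinate sum zero in the permutation module $\F_p^r$. Put
\[
Q=U\otimes U,\qquad G=Q\rtimes(K\times K),\qquad S=Q\rtimes(C\times C),
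\]
and let $Q_1=Q\rtimes(C\times1)$ and $Q_2=Q\rtimes(1\times C)$. For $p=2$ and $r=3$ we have $|G|=576$. Choose a linear character $\lambda$ of $S$ which is non-trivial on $Q$, and set
\[
\rho=p\bigl(\lambda\otimes\C[S/Q_1]+\C[S/Q_2]\bigr)+\Ind_Q^S\bigl(\C[Q]-\lambda|_Q-1\bigr).
\]
Its character is $p^2\lambda$ on $Q_1\setminus Q$, is $p^2$ on $Q_2\setminus Q$, and is zero on all other non-identity elements. Realize $\rho$ over $\F_q$, for a prime $q\equiv1\bmod|S|$, and let $\bar\rho\colon S\to H$ be its projectivization.

To see that $\bar\rho$ is fusion-preserving, let $P\le S$ and $gPg^{-1}\le S$, and write $c_g$ for conjugation by $g$ on $P$. If $P$ lies in neither $Q_1$ nor $Q_2$, then $g\in S$, since distinct conjugates of $C$ in $K$ meet trivially and $C$ is self-normalizing. If $P\le Q_2$, then $gPg^{-1}\le Q_2$, and the character values show that $\rho\circ c_g\cong\rho|_P$. If $P\le Q_1$, the same holds for $\lambda^{-1}\otimes\rho$. In each case $\bar\rho\circ c_g$ is conjugate to $\bar\rho|_P$.

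Suppose that a map $BG\to BH\pc$ extends $B\bar\rho$. The obstruction to lifting it to $B\GL_N(\F_q)\pc$ lies in $H^2(G;Z)$, where $Z$ is the Sylow $p$-subgroup of $\F_q^\times$. It vanishes on $S$, and hence vanishes by transfer. By Recollection~\ref{dz}, a lift restricts on $S$ to $\mu\otimes\rho$ for some linear character $\mu$. So $\mu\otimes\rho$ is stable.

Now compare $xt$ with its conjugates under $1\times K$, where $x\in Q$ and $1\ne t\in C\times1$. This shows that $\mu\lambda|_Q$ is invariant under $1\times K$. It is therefore trivial, as $U$ has no $\Z/r$-coinvariants. The same argument in $Q_2$ shows that $\mu|_Q$ is trivial. Thus $\lambda|_Q$ is trivial, a contradiction.
\end{proof}

\end{document}
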